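# Conformal spectrum of the open Heisenberg chain with arbitrary boundary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the open spin-1/2 Heisenberg antiferromagnet with two non-zero boundary fields of any strength and direction. We prove that its low-lying spectrum converges, with multiplicities, to that of a $c=1$ boundary conformal field theory which depends only on the angle between the fields and on the parity of the length. We also obtain the exact surface energy. No hypothesis on Bethe roots is made. We show that the fusion relation alone controls every low-lying eigenvalue of the transfer matrix, and from each of them we construct a non-polynomial solution of the homogeneous T-Q equation. A sum rule for this solution quantises the energy, and a modular argument gives the multiplicities.

---

The open Heisenberg chain
$$H=\sum_{j=1}^{L-1}\mathbf S_j\cdot\mathbf S_{j+1}+\mathbf B_1\cdot\mathbf S_1+\mathbf B_2\cdot\mathbf S_L \tag{1}$$
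is integrable for all boundary fields [1]. It is also, up to an affine transformation, the current-deformed Markov matrix of the open symmetric exclusion process, on the line where that matrix is Hermitian. When the fields are not parallel, no component of the spin is conserved and the usual Bethe Ansatz has no vacuum state.

The spectrum can nevertheless be characterised at finite size, either by polynomial solutions of an inhomogeneous T-Q equation [2–4], or by the non-polynomial Q-operator of Lazarescu and Pasquier [5], which solves the homogeneous equation. To extract an eigenvalue from such equations, one must know where the zeros of $Q$ or $T$ are. In [5] this is known for one eigenvalue, from the steady state. The other eigenvalues and the application to spin chains are left open there.

For large $L$, boundary conformal field theory makes a precise prediction [6–8]. It is supported by Bethe Ansatz calculations which rest on patterns of zeros observed on short chains [9–11]. The rigorous results known to us concern other objects: prescribed families of real Bethe roots on a ring [12], and the height function of the six-vertex model [13, 14]. They do not identify all the low-lying states of a chain, and they do not apply to (1).

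In this paper, we prove the prediction. Write $\mathbf B_k=\mathbf n_k/2\xi_k$ with $|\mathbf n_k|=1$ and $\xi_k>0$, and let $\vartheta\in[0,\pi]$ be the angle between the fields. Set $\phi=\vartheta$ for odd $L$, $\phi=\pi-\vartheta$ for even $L$, and
$$e_L=L\Big(\frac14-\ln2\Big)+\frac{\pi-1-2\ln 2}{4}-\frac14\int_0^\infty\big(e^{-\xi_1k}+e^{-\xi_2k}\big)\tanh\frac k2\,dk. \tag{2}$$

**Theorem.** *Let $E_0\le E_1\le\dots$ be the eigenvalues of $H$. Let $h_0(\phi)\le h_1(\phi)\le\dots$ be the numbers $(n+\phi/2\pi)^2+m$, with $n\in\mathbb Z$ and $m\in\mathbb Z_{\ge0}$, each repeated $p(m)$ times, where $p$ counts partitions. For every fixed $j$,*
$$\boxed{E_j=e_L+\frac{\pi^2}{2L}\Big(h_j(\phi)-\frac1{24}\Big)+o\Big(\frac1L\Big),} \tag{3}$$
*uniformly in $\vartheta$ and in $(\xi_1,\xi_2)$ in compact subsets of $(0,\infty)^2$.*

In particular, for even $L$ the gap is $\pi\vartheta/2L+o(1/L)$, whatever the strengths of the fields.

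In the first section, we control the zeros and the growth of all low-lying eigenvalues of the transfer matrix. In the second, we construct $Q$ and quantise the energy. In the third, we count the states. The longer calculations are in the appendices.

Several ingredients are borrowed. The analytic treatment of fusion relations follows Klümper and Pearce [15]. The limiting T-Q equation is of the type introduced by Bazhanov, Lukyanov and Zamolodchikov [16]. Our sum rule is a version of the dilogarithm calculations of [17], and the exchange of channels is Cardy's [18].

## I. Transfer matrices and their zeros

We write $u=v+iy$, $f^\pm(u)=f(u\pm i/2)$ and $\bar f(u)=\overline{f(\bar u)}$, and call $f$ real if $\bar f=f$. The strip $|y|\le1/2$ is denoted by $\Sigma$. Constants are independent of the size, of $\phi$, and of the $\xi_k$ in a fixed compact set.

### A. Fusion relation

Let $\mathcal L_j=u+\frac i2\boldsymbol\sigma_0\cdot\boldsymbol\sigma_j$ and
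$$K_1=i\xi_1+(u-\tfrac i2)\,\boldsymbol\sigma_0\cdot\mathbf n_1,\qquad K_2=i\xi_2+(u+\tfrac i2)\,\boldsymbol\sigma_0\cdot\mathbf n_2 .$$
We set $N=2L+2$ and
$$t(u)=(-1)^{L+1}\,\mathrm{tr}_0\big[K_2\mathcal L_L\cdots\mathcal L_1K_1\mathcal L_1\cdots\mathcal L_L\big]. \tag{4}$$
The following facts are standard [1, 2, 19]. The matrices $t(u)$ commute, are even in $u$, and are Hermitian for real $u$. They satisfy
$$t(u)=2\cos\phi\,u^N+\dots,\qquad t(\tfrac i2)=2\xi_1\xi_2,\qquad i\,t'(\tfrac i2)/t(\tfrac i2)=4H+L .$$
With $D(u)=(u^2+\xi_1^2)(u^2+\xi_2^2)$, the fusion relation is
$$(u^2+\tfrac14)\,t^+t^-=(u^2+1)^{N-1}D+u^N\,\mathrm{tr}\big[\mathcal K_2\mathcal M_L\cdots\mathcal M_1\mathcal K_1\mathcal M_1\cdots\mathcal M_L\big]. \tag{5}$$
Here $\mathcal M_j=u+i\,\mathbf s\cdot\boldsymbol\sigma_j$, where $\mathbf s$ is a spin 1. The $\mathcal K_k$ are $3\times3$ matrices, polynomial in the parameters and quadratic in $u$.

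We will also need the twisted ring with an even number $N$ of sites, for which $t=\mathrm{tr}_0[e^{i\phi\sigma_0^z}\mathcal L_N\cdots\mathcal L_1]$. These matrices commute, are Hermitian for real $u$, and have leading coefficient $2\cos\phi$. The matrix $i^{-N}t(i/2)$ is the twisted translation, $i\,t'(i/2)/t(i/2)=2H_{\rm ring}+N/2$, and
$$t^+t^-=(u^2+1)^N+u^N\,\mathrm{tr}\big[e^{2i\phi s^z}\mathcal M_N\cdots\mathcal M_1\big]. \tag{6}$$
For the ring we put $\xi_1=1$ and $\xi_2=1/2$ in all formulae below.

To normalise the eigenvalues, define
$$G(z)=\sqrt2\,\frac{\Gamma(\frac{z+1}2)}{\Gamma(\frac z2)},\qquad g_c(u)=G(c+\tfrac12+iu)\,G(c+\tfrac12-iu),\qquad \nu=\frac{g_{\xi_1}g_{\xi_2}}{g_1g_{1/2}} .$$
Since $G(z)G(z+1)=z$, we have $g_c^+g_c^-=u^2+c^2$. The function $g_c$ has no zeros or poles in $\Sigma$. By Stirling's formula and the reflection formula, $\nu=1+O(1/|v|)$ for $|v|\ge1$.

For an eigenvalue $T(u)$ of $t(u)$, which is a real polynomial, we define $\tau$ and $Y$ by
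$$\tau=\frac{T}{g_1^N\nu},\qquad \tau^+\tau^-=1+Y. \tag{7}$$
The eigenvalues of $\mathcal M_j$ are $u+i$ and $u-2i$. On the line $y=1/2$, it is therefore $|v+3i/2|$ times a unitary matrix. By (5), $DY/(u+i)^4$ is then bounded on the boundary of $\Sigma$. It also vanishes to order $N$ at $0$, so the maximum principle gives, for **every** eigenvalue,
$$\boxed{|D(u)Y(u)|\le C\,|u+i|^4\,\big|\tanh\tfrac{\pi u}2\big|^N\quad\text{in }\Sigma.} \tag{8}$$
For the ring, (6) gives $|Y|\le3|\tanh\frac{\pi u}2|^N$. We will often use the bound $|\tanh\frac{\pi u}{2}|\le\exp(-\cos\pi y/\cosh\pi v)$ in $\Sigma$.

### B. Low-lying eigenvalues

On the boundary of $\Sigma$ we have $|\tau(v\pm i/2)|^2=1+Y(v)$. Let $u_k$ be the zeros of $T$ inside $\Sigma$. The canonical factorisation of $\tau$ is
$$\tau(u)=\pm\prod_k\tanh\frac{\pi(u-u_k)}2\ \exp\int_{\mathbb R}\frac{\log(1+Y(v))}{2\cosh\pi(u-v)}\,dv. \tag{9}$$
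There is no singular factor, because $\tau$ is analytic across the boundary and behaves as a power of $u$ at infinity. We measure energies by
$$x=\frac{N}{2\pi^2}\,\frac{i\tau'}{\tau}\Big(\frac i2\Big)=\frac N{2\pi}\bigg[\sum_k\frac1{\cosh\pi u_k}-\frac12\int_{\mathbb R}\frac{\cosh\pi v}{\sinh^2\pi v}\log(1+Y)\,dv\bigg]. \tag{10}$$
Since $(ig_c'/g_c)(i/2)=-\int_0^\infty e^{-ck}\tanh\frac k2\,dk$, the energy of the open chain is exactly
$$E=e_L+\frac{\pi^2}{2N}\,x. \tag{11}$$

By (8), every eigenvalue has $x\ge-C$ and $|\tau(0)|\le e^{C/N}$. If $Y\le3\tanh^N\frac{\pi v}2$ on the real axis, the integral in (10) gives more precisely
$$x\ge-\frac{3N^2}{2\pi^2(N^2-1)}>-\frac16\quad\text{for large }N .$$

Fix $X$, and call an eigenvalue *low-lying* if $x\le X$ or $|\tau(0)|\ge e^{-X/N}$. Constants may now depend on $X$. By (8)–(10), either condition implies
$$\sum_k\frac{\cos(\pi\,\mathrm{Im}\,u_k)}{\cosh(\pi\,\mathrm{Re}\,u_k)}+\int_{\mathbb R}\frac{|\log(1+Y)|}{\cosh\pi v}\,dv\le\frac CN. \tag{12}$$

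Define $\ell$ by $e^{\pi\ell}=2N$. Fix $0<\eta<\min(\xi_1,\xi_2,\frac12)/2$, and let $\ell'=\ell-C$ with $C$ large. Then $T$ has no zero in $\Sigma$ with $|v|\le\ell'$. Indeed, suppose that $u$ is such a zero, with $y\ge0$. By (12), it is within $\eta$ of the boundary. The point $u-i/2$ is then within $\eta$ of the real axis, where (8) gives $|Y|<1$. But (7) gives $Y(u-i/2)=-1$.

We can now expand the logarithm of (9), in powers of $e^{\pi u}$ for the contributions from the right, and of $e^{-\pi u}$ for those from the left. Only odd powers occur. The zeros come in conjugate pairs, and $|\cos n\theta|\le n\cos\theta$ for odd $n$ and $|\theta|\le\pi/2$, so (12) bounds all the coefficients.

For $|v|\le\ell'$, the function $\log(1+Y)$ is analytic near the real axis and is $O(\exp(-ce^{\pi(\ell-|v|)}))$. This makes the part of the integral near $\mathrm{Re}\,u$ negligible, and allows us to displace the contour. After decreasing $\eta$ and $\ell'$, we obtain, for $|v|\le\ell'$ and $|y|\le\frac12+\eta$,
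$$\boxed{\log\epsilon\tau(u)=-4\pi\big(I_+e^{\pi(u-\ell)}+I_-e^{-\pi(u+\ell)}\big)+O\big(e^{3\pi(|v|-\ell)}\big),} \tag{13}$$
where $\epsilon=\pm1$ and $I_\pm$ are real and bounded. In particular,
$$x=I_++I_-+O(N^{-2}),\qquad \log|\tau(0)|=-\frac{2\pi}{N}x+O(N^{-3}). \tag{14}$$
For the open chain, $\tau$ is even and $\tau(i/2)=1$, so $I_+=I_-$ and $\epsilon=1$.

### C. Edge limit

The energy is carried by the regions $u\approx\pm\ell$. In appendix A, we show that low-lying eigenvalues satisfy
$$|\tau(v)-2\cos\phi|\le C\,\frac{\log d}{d}\qquad\text{for }|v|\ge\ell,\quad d=2+|v|-\ell. \tag{15}$$

We also show the following. Take a sequence of low-lying eigenvalues, with $N\to\infty$ and $\phi$ fixed. Along a subsequence, $\epsilon$ is constant, $I_+\to I$, and $\epsilon\tau(\ell+u)$ converges to a real entire function $\tau_*$. With
$$w=e^{-\pi u},\qquad V=e^{iw}\tau_*,$$
this function has three properties.

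**(a)** $\tau_*$ is bounded for $|y|\le1$, and $\tau_*^+\tau_*^-=1+e^{-w}\hat Y$ with $\hat Y$ bounded in $\Sigma$.

**(b)** As $v\to-\infty$ in $\Sigma$, $\tau_*\to1$ and $\tau_*'/\tau_*=-4\pi^2Ie^{\pi u}+O(e^{3\pi v})$.

**(c)** $V$ is bounded for $y\ge1$. There is a real $b$ such that
$$V=2\epsilon\cos\phi+b/u+O(|u|^{-3/2})$$
as $u\to\infty$ in $\{y\ge9/8\}\cup\{v\ge0,\ |y|\le2\}$.

The strengths of the fields have disappeared from these properties.

## II. The Q-function at the edge

In this section $0<\phi<\pi$, and we use only (a), (b) and (c).

### A. Construction of Q

We want to solve the homogeneous T-Q equation
$$\tau_*(u)Q(u)=Q(u+i)+Q(u-i). \tag{16}$$
Setting $Q=e^{iw/2}\mathcal Q$ turns it into $V\mathcal Q=\mathcal Q(u+i)+\mathcal Q(u-i)$. Choose $\psi$ with $0<|\psi|<\pi$ and $\cos\psi=\epsilon\cos\phi$, and fix its sign so that $\alpha=-b/(2\sin\psi)\le0$.

By (c), the functions $f_\pm=(e^{\psi u}u^\alpha)^{\pm1}$ solve the equation up to relative errors $O(|u|^{-3/2})$. Variation of constants, starting from $+i\infty$, gives a Volterra equation on the points $u+ik$, $k\ge1$. Its kernel is $O(|u+ik|^{-3/2})$, because $|f_+(u+ik)/f_+(u)|$ is bounded when $\alpha\le0$. Iterating it produces an analytic solution, which the recursion extends to an entire function, with
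$$\mathcal Q=e^{\psi u}u^\alpha\big(1+O(|u|^{-1/2})\big)\quad\text{in }\{y\ge\tfrac18\}\cup\{v\ge0,\ y\ge-1\}. \tag{17}$$
One more step of the recursion gives $\mathcal Q=O(f_+)$ for large $u$ with $y\ge0$. No two zeros of $Q$ differ by $i$, since (16) would then propagate them to $+i\infty$.

We now show that $Q$ is real. The function $\bar Q$ also solves (16), so the Wronskian $\omega=Q^+\bar Q^--Q^-\bar Q^+$ is $i$-periodic. Write $\mathcal Q_k=\mathcal Q(u+ik/2)$, and use (16) to eliminate $Q^-$ and $\bar Q^+$. This gives
$$\omega=-\hat Y\mathcal Q_1\bar{\mathcal Q}_{-1}+\tau_*^+\mathcal Q_1\bar{\mathcal Q}_{-3}+\tau_*^-\mathcal Q_3\bar{\mathcal Q}_{-1}-e^{-w}\mathcal Q_3\bar{\mathcal Q}_{-3}.$$
Hence $|\omega|\le Ce^{2\psi v}$ in $\Sigma$. As $0<|2\psi|<2\pi$, all the Fourier coefficients of $\omega$ vanish.

The ratio $\bar Q/Q$ is therefore $i$-periodic. It has no zeros or poles, since $Q$ does not vanish on a whole progression $u+i\mathbb Z$. It tends to $1$ as $v\to+\infty$. As $v\to-\infty$ with $1\le y\le2$, it is $O(e^{C|w|})$, by (16), (17) and (a). It is thus an entire function of $w^2$, without zeros and of order at most $1/2$. It must be constant, so $\bar Q=Q$.

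For this real solution, (16) reads
$$\tau_*(u)\,\mathcal Q(u)=\bar{\mathcal Q}(u-i)\,\big(1+a(u)\big),\qquad a(u)=\frac{Q(u+i)}{Q(u-i)}=e^{-iw}\,\frac{\mathcal Q(u+i)}{\bar{\mathcal Q}(u-i)}. \tag{18}$$
Take $u=v+i/2$ and let $v\to-\infty$. Then $a\to0$ and $\tau_*\to1$, so (17) gives $e^{i\pi\alpha}=e^{-i\psi-i\pi\alpha}$. In other words,
$$\boxed{\alpha\in\mathbb Z-\frac{\psi}{2\pi}.} \tag{19}$$

### B. Quantisation of the energy

In appendix B, we multiply together the Bethe equations $a(\lambda)=-1$ for all the zeros of $Q$ to the right of a vertical line, and send that line to $-\infty$. The result is the sum rule
$$\boxed{I+\frac1{24}\in\alpha^2+\mathbb Z.} \tag{20}$$
For the ring, the same applies to $I_-$, by considering $T(-u)$.

Put $h=x/2+1/24$. By (14), (19) and (20), every limit point of $h$ along low-lying eigenvalues has the following form:
$$\text{open chain:}\quad h\in\Big(n+\frac\phi{2\pi}\Big)^2+\mathbb Z, \tag{21}$$
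$$\text{ring:}\quad 2h\in\Big(\frac{n_+}2+\frac\phi{2\pi}\Big)^2+\Big(\frac{n_-}2+\frac\phi{2\pi}\Big)^2+\mathbb Z. \tag{22}$$
Here $n$ and $n_\pm$ are integers. The $n_\pm$ are both even if $\epsilon=1$, and both odd if $\epsilon=-1$.

## III. Multiplicities

We first reach $\phi=0$ by continuity. We then count the states at that point, and finally carry the count back to all angles.

### A. Dependence on the angle

For the open chain, take both fields in the $xy$ plane. Rotating each spin about the $z$ axis, we can keep the fields fixed and twist each bond by $\phi/(L-1)$ instead. The twist of the ring can be spread in the same way.

Let $\mathsf h(\phi)$ be the resulting operator with eigenvalues $h$. It is entire in $\phi$. Since it is $N$ times a sum of $O(N)$ terms, each depending on $\phi$ through an angle of order $\phi/N$, we have $\|\mathsf h''\|\le C$ for bounded complex $\phi$.

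For real $\phi$ we know that $\mathsf h(\phi\pm1)\ge-C$. Taylor's formula then gives $\pm\mathsf h'(\phi)\le\mathsf h(\phi)+C$. Choose $C$ so that $A=\mathsf h(\phi_0)+C\ge1$, with $\phi_0$ real. For complex $|\phi-\phi_0|\le1$, we obtain
$$\big\|A^{-1/2}\big(\mathsf h(\phi)-\mathsf h(\phi_0)\big)A^{-1/2}\big\|\le C'|\phi-\phi_0|. \tag{23}$$
By the min-max principle, $\log(h+C)$ is Lipschitz in real $\phi$ for each ordered eigenvalue, uniformly in its index and in the size.

Take a sequence of low-lying eigenvalues at $\phi=0$, and follow the ordered eigenvalues with the same indices. A subsequence converges to a Lipschitz function $h(\phi)$ on $[0,1]$. By (21) and (22), for each $\phi>0$,
$$h(\phi)-\frac{\phi^2}{4\pi^2}=c+\frac{k\phi}{2\pi},$$
with $k\in\mathbb Z$, and with $c\in\mathbb Z$ for the open chain or $c\in\frac14\mathbb Z$ for the ring.

There are countably many pairs $(c,k)$. At almost every $\phi$, the derivative of the left side is therefore $k/2\pi$, so that $k$ is bounded there. Letting $\phi\to0$, we find that the limit points at $\phi=0$ satisfy
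$$\boxed{h\in\mathbb Z\ \text{ (open chain)},\qquad h\in\tfrac14\mathbb Z_{\ge0}\ \text{ (ring)}.} \tag{24}$$
The sign for the ring comes from $x>-1/6$.

This holds uniformly for $(\xi_1,\xi_2)$ in compact sets, and the eigenvalues are continuous in those parameters. Let $d_j(L)$ be the number of eigenvalues of the open chain at $\phi=0$ with $|h-j|<1/2$. For large $L$, **this number does not depend on the strengths of the fields**. We may thus choose them as we like.

### B. The lowest level

Take $L$ even, $\phi=0$, $\xi_1=1$ and $\xi_2=1/2$. Then $\nu=1$, and (5) implies
$$T^+T^-\equiv(u^2+1)^N \pmod{u^N},\qquad T=2u^N+O(u^{N-2}). \tag{25}$$
In appendix C, we show that (25) has a real solution $T^0$ with the following properties.

1. $T^0$ has no zero in $\Sigma$, and $0\le Y^0\le3\tanh^N\frac{\pi v}2$ on the real axis.
2. Every real solution satisfies $|T|\le|T^0|$ in $\Sigma$.
3. Every real solution other than $T^0$ has a real zero.
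4. $T^0$ is an eigenvalue of (4).

By (10) and property 1, $T^0$ has $-1/6<x^0\le0$. By (24), its level $h$ tends to $0$.

Any other low-lying eigenvalue has a real zero $v$, and (15) forces $|v|\le\ell+C$. The Schwarz lemma gives
$$|T(0)/T^0(0)|\le|\tanh\tfrac{\pi v}2|\le e^{-c/N}.$$
By (14), $x\ge x^0+c'$, and so $h\ge1-o(1)$ by (24).

The eigenspace of $T^0$ is therefore the ground space of $H$. This space is one-dimensional. Indeed, take the fields along the $x$ axis and rotate every second spin by $\pi$ about the $z$ axis. For a suitable orientation of the $x$ axis, $H$ becomes irreducible with non-positive off-diagonal entries, and the Perron–Frobenius theorem applies. We conclude that, for large even $L$,
$$\boxed{d_0(L)=1,\ \text{ and there is no lower level.}} \tag{26}$$

### C. Crossed channel

Now take $\phi=0$ and $\xi_1=\xi_2=1/2$, with $L$ of either parity. For even $M$, define
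$$Z(L,M)=\sum\tau(0)^M,$$
where the sum runs over the eigenvalues of the open chain, with multiplicity.

At $u=0$, both $K_1$ and $K_2$ are multiples of rank-one projectors, and $\mathcal L_j^{t_0}=-\sigma_0^y\mathcal L_j\sigma_0^y$. Let $A_{ab}$ be the entries of $\mathcal L_L\cdots\mathcal L_1$ in the eigenbasis of $\boldsymbol\sigma_0\cdot\mathbf n_2$. Then $t(0)=\pm A_{++}A_{--}$ for even $L$, and $t(0)=\pm A_{+-}A_{-+}$ for odd $L$. Tracing over each physical site in turn gives
$$\mathrm{Tr}\,t(0)^M=\langle\mathcal N|\,t_{\rm ring}(0)^LU^L\,|\mathcal N\rangle,$$
where $\mathcal N$ is a Néel state of the untwisted ring with $2M$ sites, and $U=t_{\rm ring}(i/2)$ is the translation. Hence
$$Z(L,M)=\sum_kW_k(M)\,\Lambda_k^L,\qquad\Lambda_k=\tau_k(0)\,\tau_k(i/2). \tag{27}$$
The sum is over eigenvalues of the ring with $\tau_k(i/2)=\pm1$. The weights $W_k$ are non-negative and do not depend on $L$.

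We first show that $Z$ is bounded when $M/L$ stays in a compact subset of $(0,\infty)$. We use a doubling argument; one of similar spirit appears in recent work on the Haldane gap [20]. Since $|\Lambda_k|\le e^{C/M}$, equation (27) gives
$$Z(L,M)\le e^{C(L-L')/M}Z(L',M)\quad\text{for even }L'\le L. \tag{28}$$
For large even $L$, (14) and (26) show that one open eigenvalue has $|\tau(0)|\le e^{1/L}$, and all the others have $|\tau(0)|\le e^{-\pi/L}$. Choosing an even $L'\in[L/3,L/2]$ and an integer $R$, we get
$$Z(L,RL)\le e^R+e^{-\pi R/2}Z(L,RL')\le e^R+e^{2C/R-\pi R/2}\,Z(L',RL').$$
For $R$ large, $Z(L,RL)$ is therefore bounded. The general case follows from (28), with $L'$ the largest even integer below $\min(L,M/R)$.

Comparing with $Z$ at about half the value of $M$, or of $L$, shows that the eigenvalues which are not low-lying contribute uniformly little to either sum as $X\to\infty$. In particular, the $d_j(L)$ are bounded.

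By (13), the low-lying $\Lambda_k$ tend to $1$. It follows that $Z(L+1,M)-Z(L,M)\to0$ when $M/L\to s>0$. Subsequential limits of $d_j(L)$ and $d_j(L+1)$ thus define the same Dirichlet series in $s$, and so they are equal. Being integers, the $d_j(L)$ are eventually equal to constants $d_j$. The same reasoning excludes negative levels for odd $L$.

Now take a subsequence of $M$ along which the total weight of each level of the ring converges, and let $L\sim M/s$. By (14) and (24), for all $s>0$,
$$\sum_{j\in\mathbb Z_{\ge0}}d_j\,e^{-2\pi s(j-1/24)}=\sum_{h\in\frac14\mathbb Z_{\ge0}}W_h\,e^{-2\pi(h-1/24)/s}. \tag{29}$$

This identity determines the $d_j$. Put $q=e^{2\pi iz}$, let $\eta_D$ be the Dedekind function, and define
$$F(z)=\sum_jd_jq^{j-1/24},\qquad F_0(z)=\frac1{\eta_D(z)}\sum_{n\in\mathbb Z}q^{n^2}.$$
The function $F_0$ has no zeros in the upper half-plane, and $F_0(-1/z)=2^{-1/2}\eta_D(z)^{-1}\sum_n q^{n^2/4}$.

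The ratio $f=F/F_0$ has period $1$, and by (29), $f(-1/z)$ has period $4$. Hence $f$ is invariant under $\Gamma_0(4)$. It is bounded at the cusps $\infty$ and $0$.

The remaining cusp $1/2$ has width one. Write $z=z'/(2z'+1)$ and $q'=e^{2\pi iz'}$. Near this cusp, (29) gives
$$|F(z)|\le F(i\,\mathrm{Im}\,z)\le C|q'|^{-1/6},\qquad\text{whereas}\quad|F_0(z)|\asymp|q'|^{1/4-1/24}.$$
So $f=O(|q'|^{-3/8})$, and the singularity is removable. Thus $f$ is constant, and equal to $d_0=1$:
$$\boxed{\sum_jd_jq^j=\sum_{n\in\mathbb Z}q^{n^2}\sum_{m\ge0}p(m)q^m.} \tag{30}$$

### D. Summary: proof of the theorem

Take any sequence of lengths and of field strengths in a compact set. By (30) and section III A, a subsequence of the ordered levels converges, locally uniformly in $\phi\in\mathbb R$. The limit spectrum is discrete and $2\pi$-periodic. By (21), for $\phi\notin\pi\mathbb Z$, each level lies on one of the curves
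$$\gamma_{n,m}(\phi)=(n+\phi/2\pi)^2+m,\qquad n,m\in\mathbb Z .$$

We must check that no multiplicity is transferred when two curves cross. Fix $\phi_0$, and draw a small circle around one limit level. By (23), the resolvent of $\mathsf h(\phi)$ exists on this circle for complex $\phi$ in a neighbourhood of $\phi_0$ which does not depend on $L$. The characteristic polynomial of the enclosed eigenvalues has bounded holomorphic coefficients there, and so has its limit.

For each real $\phi\notin\pi\mathbb Z$, that limit is a product of factors $h-\gamma_{n,m}(\phi)$. There are countably many such products. One of them occurs for uncountably many $\phi$, and hence for all $\phi$ near $\phi_0$. Each curve therefore carries a multiplicity $c(n,m)$ which is constant along it.

Periodicity in $\phi$ gives $c(n+1,m)=c(n,m)$. Comparing with (30) at $\phi=0$ then gives $c(n,m)=p(m)$, with $p(m)=0$ for $m<0$. The limit does not depend on the subsequence. Finally, (11) reads $E=e_L+\frac{\pi^2}{N}(h-\frac1{24})$, and (3) follows. ∎

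## IV. Conclusion

We have obtained the complete spectrum of the open Heisenberg chain at order $1/L$, for arbitrary non-zero boundary fields. The proof uses a non-polynomial solution of the homogeneous T-Q equation, as advocated in [5]. In that paper, the necessary information on its zeros comes from the steady state. Here it comes from the unitarity bound (8), which holds for all eigenvalues at once.

The strengths of the fields enter (3) only through the surface energy. This agrees with Affleck's argument that a boundary field is marginally relevant at the isotropic point [7].

We have not treated vanishing fields, nor the expected crossover at fields of order $1/\log L$, and we have no rate in (3). The anisotropic chain also remains open. At generic anisotropy, the construction of section II A meets small denominators.

## Appendix A: Growth of the eigenvalues

### 1. Bound in the plane

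Let $\rho(v)=1/(2\cosh\pi v)$. For $y\ge0$ we have
$$\int\log|u-v'|\,\rho(v')\,dv'=\log|G(\tfrac12-iu)|,$$
as one checks by Fourier transforming the derivative in $y$. Together with $G(z)=G(1-z)\tan\frac{\pi z}2$, this shows that
$$\Phi(u)=N\int\log|(u-v')^2+1|\,\rho(v')\,dv'$$
equals $N\log|g_1|$ for $|y|\le1$, and $N\log|g_1\tanh\frac\pi2(u-\frac i2)|$ for $y\ge1$.

We claim that, outside the box $|v|<\ell'$, $|y|<1$,
$$\big|(1+u^{-2})\,T(u)\big|\le Ce^{\Phi(u)}. \tag{A1}$$
On the vertical sides of the box, this follows from (13), and from $\tau(u)=(1+Y(u-i/2))/\tau(u-i)$ when $y\ge1/2$. On the top side, (5) at $u=v+i/2$ and the lower bound on $|T(v)|$ from (13) give
$$|v|\,|T(v+i)|\le C(1+|v|)\,|g_1(v+i)|^N,$$
which is (A1). The bottom side follows by conjugation.

The measure $N\rho\,dv'$ has bounded mass on $|v'|>\ell'$, and decays exponentially there. Replace the corresponding part of $\Phi$ by the potential of the same total charge, placed at $\pm(\ell'-1)$. Outside the box, this changes $\Phi$ by $O(1)$ and makes it harmonic, with growth $N\log|u|$. The maximum principle in the exterior domain proves (A1).

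Define
$$\theta=\frac{\epsilon T}{g_1^N},\qquad V_N=\frac{\theta}{\tanh^N\frac\pi2(u-\frac i2)}.$$
By (A1), $\theta$ is bounded in the half-planes $|v|\ge\ell'$, and $V_N$ is bounded for $y\ge1$ away from $u=i$. The functions $\epsilon\tau(\ell+u)$ therefore form a normal family on $\mathbb C$. Since $\tanh^N\frac\pi2(\ell+u)\to e^{-w}$, their limits satisfy (a), (b) and the first part of (c).

### 2. Behaviour at infinity

We glue these functions into one real function $W$. For $y>9/16$ we set $W=V_N^+$, and we use conjugation for $y<-9/16$. For $|y|<9/16$ we set
$$W=\begin{cases}\theta,&|v|>\ell',\\[2pt] \hat Y_N=Y\coth^N\frac{\pi u}2,&1<|v|<\ell',\\[2pt]0,&|v|<1.\end{cases}$$
The identity
$$\hat Y_N=V_N^+\,\epsilon\tau^-/\nu^+-\coth^N\tfrac{\pi u}2$$
and (8) show that $W$ is bounded.

Consider the jump $J$ of $W$ across $y=9/16$. For $1<|v|<\ell'$, the same identity and (13) give $J=O(e^{\pi(|v|-\ell)}+1/|v|)$. For $|v|>\ell'$,
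$$J=\theta^+-\theta+O(e^{\pi(\ell-|v|)}),$$
and Cauchy's estimate in the half-plane gives $\theta'=O(1/(1+|v|-\ell'))$. Thus $|J|\le C/d$ on the horizontal lines, where $d=2+\mathrm{dist}(u,\{0,\pm\ell\})$. The jumps across the vertical segments are bounded.

At fixed $N$, the function $W$ tends to $2\epsilon\cos\phi$ at infinity. At distance at least $1/16$ from the cuts, we therefore have
$$W(u)-2\epsilon\cos\phi=\frac1{2\pi i}\int\frac{J(z)\,dz}{z-u}=O\Big(\frac{\log d}{d}\Big). \tag{A2}$$
This proves (15).

In the edge limit, (A2) gives $\tau_*=2\epsilon\cos\phi+O(\log|u|/|u|)$ on discs of radius $v/2$ centred at large real $v$. Hence $\tau_*'=O(\log v/v^2)$ for bounded $y$. The limiting jump is then $O(\log v/v^2)$ on the right, and $O(e^{\pi v})$ on the left.

By Liouville's theorem, the Cauchy representation also holds for the limit of $W$. Inserting
$$\frac1{z-u}=-\frac1u+\frac z{u(z-u)}$$
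gives the expansion in (c), with an error $O(\log^2|u|/|u|^2)$. The coefficient $b$ is real by symmetry. On the right, the bound on $\tau_*'$ extends the expansion to $|y|\le2$.

## Appendix B: Sum rule

Write $\varphi=Q'/Q-\psi=\kappa+\chi$, where $\chi=\pm\frac i2w'$ for $\pm y>0$. Then $\kappa=\mathcal Q'/\mathcal Q-\psi$ for $y>0$, and $\kappa$ is given by conjugation for $y<0$. By (17),
$$\kappa=\frac\alpha u+O\Big(\frac{|u|^{-1/2}}{1+|y|}\Big)\qquad\text{for }|y|\ge\tfrac14,$$
and for all $y$ when $v$ is large and positive.

Let $Bf(u)=\int_{-1}^1f(u+it)\,dt$. On a vertical line $\mathrm{Re}\,u=v$ free of zeros of $Q$, we define
$$\Psi=-\frac12\lim_{Y_0\to\infty}\int_{-Y_0}^{Y_0}\varphi\,B\varphi\,dy .$$
Put $w_0=e^{-\pi v}$. A direct calculation gives $B\chi=-\Gamma$, where $\Gamma=(w_0+w)\mathbf 1_{|y|<1}$, and $\int\chi\Gamma\,dy=-2w_0^2$. Hence
$$\Psi=\int\kappa\Gamma\,dy-\frac12\int\kappa\,B\kappa\,dy-w_0^2. \tag{B1}$$
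In particular, $\Psi\to0$ as $v\to+\infty$. We evaluate $\Psi$ in two ways.

### 1. By residues

By (17), $Q$ has a finite number $k$ of zeros $\lambda$ to the right of the line, counted with multiplicity. Write $Q=Q_L\prod_\lambda(u-\lambda)$, and $\varphi_L=Q_L'/Q_L-\psi$.

Integrate $\varphi(u)\varphi(u+it)$ around a large rectangle whose left side is on the line. For almost every $t$, the sum of the residues is
$$\sum_\lambda\big[\varphi_L(\lambda+it)+\varphi_L(\lambda-it)\big],$$
because the terms involving two zeros cancel in pairs. Now integrate over $t\in[-1,1]$. On the horizontal sides, $B\varphi=B\kappa\to0$. The right side vanishes in the limit by (B1). We obtain
$$\Psi=2\pi\sum_\lambda B\varphi_L(\lambda).$$

Equation (16) gives $Q(\lambda+i)/Q(\lambda-i)=-1$ at each zero. Also,
$$\prod_{\lambda,\lambda'}\frac{\lambda-\lambda'+i}{\lambda-\lambda'-i}=(-1)^k .$$
Hence $\prod_\lambda Q_L(\lambda+i)/Q_L(\lambda-i)=1$, which means that
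$$\Psi\in-4\pi\psi k+4\pi^2\mathbb Z. \tag{B2}$$

### 2. Asymptotically

By (17) and (18), $a$ is unimodular on the real axis, with argument $-w+O(1)$ as $v\to-\infty$. We can therefore let $v\to-\infty$ through points where $a(v)=1$. Put $\delta=\int_{-1}^1\kappa\,dy$. Since $a=e^{i(B\varphi+2\psi)}$, this choice means that
$$w_0-\delta/2\in\psi+\pi\mathbb Z. \tag{B3}$$

For $0\le y\le1/2$ we have $a'/a=i\pi w+o(1)$. It follows that $|a(v+iy)|\le e^{-w_0y}$, that $a(v+is/\pi w_0)\to e^{-s}$, and that $|1+a|\ge c$. By (18), the line is then free of zeros of $Q$, and
$$\kappa(u)=\kappa(u-i)-\tau_*'/\tau_*+\beta,\qquad\beta=\frac{a'}{1+a},\qquad 0<y\le\tfrac12. \tag{B4}$$

Extend $\beta$ by conjugation to $-\frac12\le y<0$, and by zero to $|y|>\frac12$. Then $\kappa-\beta\to0$, both uniformly and in $L^2(dy)$. Moreover $\int|\beta|\,dy\le C$, and
$$\int\beta\,dy=2\,\mathrm{Im}\log\frac{1+a(v+i/2)}{2}\to0 .$$
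Since $\int\beta\,B\beta\,dy=(\int\beta\,dy)^2$, we conclude that $\delta\to0$ and $\int\kappa\,B\kappa\,dy\to0$.

Next, $w(u-i)=-w(u)$, so (B4) gives
$$\int\kappa\Gamma\,dy=w_0\delta-\int_{-1/2}^{1/2}w\,\frac{\tau_*'}{\tau_*}\,dy+2\,\mathrm{Re}\int_0^{1/2}w\beta\,dy .$$
By (b), the second term tends to $4\pi^2I$. After an integration by parts, the third is
$$2\pi\,\mathrm{Re}\int_0^{1/2}w\log(1+a)\,dy+o(1)\ \longrightarrow\ 2\int_0^\infty\log(1+e^{-s})\,ds=\frac{\pi^2}6 .$$
Inserting this into (B1), we find
$$\Psi=4\pi^2\Big(I+\frac1{24}\Big)-\Big(w_0-\frac\delta2\Big)^2+o(1). \tag{B5}$$

Finally, we count the zeros by following $\arg Q$ along the upper half of the rectangle. By (17), the factor $\mathcal Q$ contributes $\pi\alpha+o(1)$; on the last segment this uses $\mathrm{Re}\int_0^{1/2}\kappa\,dy\to0$. The factor $e^{iw/2}$ contributes $w_0/2$. Hence
$$k=\alpha+w_0/2\pi+o(1).$$
By (19) and (B3), both $2\pi(k-\alpha)$ and $w_0-\delta/2$ lie in $\psi+\pi\mathbb Z$, so they are eventually equal. Equations (B2) and (B5) now give, modulo $\mathbb Z$,
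$$I+\frac1{24}\equiv(k-\alpha)^2-\frac{\psi k}\pi+o(1)\equiv\alpha^2+o(1),$$
where we used (19) again. This is (20).

## Appendix C: Comparison with the real solution

### 1. Fusion hierarchy

Let $T$ be a real solution of (25). We first recover the two polynomial solutions [21] of
$$TQ=(u+\tfrac i2)^NQ(u-i)+(u-\tfrac i2)^NQ(u+i). \tag{C1}$$
For $\deg Q\le N+1$, the difference of the two sides has degree at most $2N-1$. Requiring it to vanish to order $N$ at $i/2$ imposes $N$ linear conditions. By (25), it then vanishes to order $N$ at $-i/2$ too, and so it is zero.

There are thus two independent real solutions $P$ and $Q$. By (C1), their Wronskian divided by $u^N$ is periodic, hence constant. We can take $Q$ monic, with $\deg Q\le N/2$, and $P^+Q^--P^-Q^+=iu^N$.

Following the fusion hierarchy of [5], we put $c_s=(s+1)/2$ and
$$T_s(u)=-i\big[P(u+ic_s)Q(u-ic_s)-P(u-ic_s)Q(u+ic_s)\big],\qquad\tau_s=T_s/g_{c_s}^N .$$
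Then $\tau_0=\tanh^N\frac{\pi u}2$ and $\tau_1=\tau$, and the Plücker identity gives
$$\tau_s^+\tau_s^-=1+\tau_{s-1}\tau_{s+1}. \tag{C2}$$
In $\Sigma$, we have $\tau_s\to s+1$ as $|v|\to\infty$. We also have $|\tau_s|\le C_N\,s$ for $s\ge1$, because $|T_s|\le C_Ns(|u|+s)^N$ and $|g_{c_s}|\asymp|u|+s$.

### 2. The comparison

Suppose that $Q^0$ has $N/2$ real zeros. Then $f=P^0/Q^0=u+O(1)$ is analytic for $y\ge1/2$, and
$$\mathrm{Im}f(v+i/2)=\frac{v^N}{2|Q^0(v+i/2)|^2}\ge0 .$$
The minimum principle gives $\mathrm{Im}f\ge y-\frac12$ in that half-plane. For $s\ge1$ and $u\in\Sigma$, it follows that
$$|T_s^0(u)|\ge s\,|Q^0(u+ic_s)Q^0(u-ic_s)| .$$
So $|\tau_s^0|\ge c_Ns$ in $\Sigma$, and $\tau_s^0>0$ on the real axis.

For any other real solution, let $\zeta_0=0$ and $\zeta_s=\sup_\Sigma\log|\tau_s/\tau_s^0|$. This sequence is non-negative and bounded. On the boundary of $\Sigma$, (C2) gives
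$$|\tau_s|^2=1+\tau_{s-1}\tau_{s+1}\le e^{\zeta_{s-1}+\zeta_{s+1}}\,|\tau_s^0|^2 .$$
By the maximum principle, $2\zeta_s\le\zeta_{s-1}+\zeta_{s+1}$. A bounded, convex, non-negative sequence starting at $0$ vanishes, and this proves property 2.

The same argument with $s+1$ in place of $\tau_s^0$ gives $|\tau_s|\le s+1$. Since $Y=\tau_0\tau_2$, this completes property 1.

Such a $Q^0$ exists, by Griffiths' argument [22]. Write $\lambda_j=\frac12\tan(k_j/2)$ for $1\le j\le N/2$. The map
$$k_j\mapsto\frac1N\Big[2\pi\Big(j-\frac{N+2}4\Big)+2\sum_m\arctan(\lambda_j-\lambda_m)\Big]$$
sends the cube $|k_j|\le\pi(1-2/N)$ into itself. A fixed point gives distinct real solutions of the Bethe equations. Equation (C1) then defines a polynomial $T^0$, and evaluating it near $\pm i/2$ and at infinity gives (25).

For property 3, consider the ratio of the second term to the first on the right side of (C1). It is unimodular on the real axis and tends to $1$ at both ends. Its argument $\mathcal Z(v)$ increases by at least $2\pi(N-\deg Q)\ge\pi N$. Hence $TQ$ has at least $N/2$ distinct real zeros.

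If $T$ has none, then $Q$ has $N/2$ real zeros and can itself play the role of $Q^0$. Property 2 then holds in both directions, and so $T=T^0$.

### 3. The real solution is an eigenvalue

By this uniqueness, $T^0$ is even, and $Q^0(-u)=\pm Q^0(u)$. As $N/2=L+1$ is odd, $Q^0=u\,q(u)$ with $q$ even. Equation (C1) becomes
$$uT^0q=(u+\tfrac i2)^{2L+1}\,r(u-\tfrac i2)\,q(u-i)+(u-\tfrac i2)^{2L+1}\,r(-u-\tfrac i2)\,q(u+i),$$
where $r(z)=(z+i\xi_1)(z-i\xi_2)$. This is Sklyanin's equation for antiparallel fields [1]. The Bethe vector built on the $L/2$ positive roots $\lambda_j$ of $q$ is therefore an eigenvector with eigenvalue $T^0$, provided that it does not vanish.

By the norm formula [23], its pairing with the dual vector is a non-zero factor times the determinant of
$$\mathcal Z'(\lambda_j)\,\delta_{jk}+\frac2{1+(\lambda_j-\lambda_k)^2}-\frac2{1+(\lambda_j+\lambda_k)^2}.$$
Since $T^0$ has no real zero, $\mathcal Z$ passes exactly once through each odd multiple of $\pi$ in its range. Hence $\mathcal Z'(\lambda_j)\ge0$. The rest of the matrix is positive definite, because $2/(1+v^2)$ has a positive Fourier transform. The determinant is thus positive, which proves property 4.

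## References

1. E. K. Sklyanin, J. Phys. A **21**, 2375 (1988).
2. J. Cao, W.-L. Yang, K. Shi and Y. Wang, Nucl. Phys. B **875**, 152 (2013).
3. R. I. Nepomechie, J. Phys. A **46**, 442002 (2013).
4. N. Kitanine, J.-M. Maillet and G. Niccoli, J. Stat. Mech. P05015 (2014).
5. A. Lazarescu and V. Pasquier, *Bethe Ansatz and Q-operator for the open ASEP*, arXiv:1403.6963.
6. F. C. Alcaraz, M. N. Barber, M. T. Batchelor, R. J. Baxter and G. R. W. Quispel, J. Phys. A **20**, 6397 (1987).
7. I. Affleck, J. Phys. A **31**, 2761 (1998).
8. C. G. Callan, I. R. Klebanov, A. W. W. Ludwig and J. M. Maldacena, Nucl. Phys. B **422**, 417 (1994).
9. H. Frahm, J. H. Grelik, A. Seel and T. Wirth, J. Phys. A **44**, 015001 (2011).
10. R. I. Nepomechie and C. Wang, J. Phys. A **47**, 032001 (2014).
11. J.-S. Dong et al., Chin. Phys. B **32**, 017501 (2023).
12. K. K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.
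13. H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268.
14. E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, arXiv:2610.07454.
15. A. Klümper and P. A. Pearce, Physica A **183**, 304 (1992).
16. V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, Commun. Math. Phys. **190**, 247 (1997).
17. A. Klümper, M. T. Batchelor and P. A. Pearce, J. Phys. A **24**, 3111 (1991); C. Destri and H. J. de Vega, Nucl. Phys. B **438**, 413 (1995).
18. J. L. Cardy, Nucl. Phys. B **324**, 581 (1989).
19. L. Mezincescu and R. I. Nepomechie, J. Phys. A **25**, 2533 (1992).
20. OpenAI, *The periodic spin-one Haldane gap*, preprint (2026); D. Richards-Smith, arXiv:2611.39275.
21. G. P. Pronko and Yu. G. Stroganov, J. Phys. A **32**, 2333 (1999); E. Mukhin, V. Tarasov and A. Varchenko, arXiv:0706.0688.
22. R. B. Griffiths, Phys. Rev. **133**, A768 (1964).
23. Y.-S. Wang, Nucl. Phys. B **622**, 633 (2002); N. Kitanine, K. K. Kozlowski, J.-M. Maillet, G. Niccoli, N. A. Slavnov and V. Terras, J. Stat. Mech. P10009 (2007).
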